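\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{remarks}[proposition]{Remarks}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\can}{{\rm can}}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Oo}{\mathcal{O}}
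\newcommand{\Vv}{\mathcal{V}}

\begin{document}
\title[Schemes without the resolution property]{Schemes with affine diagonal and
without the resolution property: comatrix corings, descent, $K$-theory and Brauer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Totaro showed that a noetherian scheme on which every coherent sheaf is a quotient of a
vector bundle has affine diagonal, and raised the question of the converse. We show that the
converse is false. Over an arbitrary field, we construct an integral threefold and a normal
toric fourfold with affine diagonal that do not have the resolution property. The
obstruction is that the canonical maps from the comatrix corings of the vector bundles to
the coring of an affine covering are not jointly surjective. The threefold also carries a
perfect complex that is not strictly perfect, and a torsion class in $H^2(X,\Gm)$ that does
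not come from an Azumaya algebra. The examples are not separated.
\end{abstract}

\maketitle

\section*{Introduction}
A noetherian scheme is said to have the \emph{resolution property} if every coherent sheaf
on it is a quotient of a vector bundle. This is the hypothesis that allows one to compute
with global locally free resolutions, and the problem of deciding when it is satisfied goes
back to \cite{SGA6}. It holds in the presence of an ample family of line bundles, and
therefore for regular schemes with affine diagonal, see \cite{SGA6,BS}. Singular schemes
may have no nontrivial line bundles at all, and much less is known about them. Schr\"oer and
Vezzosi \cite{SV} proved the resolution property for normal separated surfaces, and Gross
\cite{Gross1} removed the normality assumption. Mathur and Schr\"oer \cite{MS} proved that it
holds for reduced separated excellent schemes outside a closed subset of codimension at
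least three. For the case of toric varieties, we refer to \cite{Payne}.

The familiar scheme without the resolution property is the affine plane with a doubled
origin. Totaro \cite[Prop.~1.3]{Totaro} explained this example: the resolution property
forces the diagonal to be affine, that is, the intersection of two affine open subsets has
to be affine. He asked about the converse, in the setting of algebraic stacks
\cite[Question~1]{Totaro}; see also \cite{Gross2}. If stabilizers of positive dimension are
allowed, then the converse fails for the classifying stack of a non-isotrivial torus over a
nodal curve \cite[Exp.~X, 1.6]{SGA3}. As far as we know, no counterexample has been given
among schemes, algebraic spaces or Deligne--Mumford stacks. The aim of this paper is to give
counterexamples that are schemes of finite type over a field.

We phrase the obstruction using the Galois theory of comatrix corings, due to El Kaoutit and G\'omez
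Torrecillas \cite{EG1,EG2} and to Caenepeel, De Groot and Vercruysse \cite{CDV}. The fact
that we take from \cite[Sec.~3]{CDV} is that the canonical map
$\Sigma^*\ot_B\Sigma\to\Cc$ of a finitely generated projective comodule is an evaluation
map, so that it detects whether $\Sigma$ generates. If $X$ has affine diagonal, then the
quasi-coherent sheaves on $X$ are the comodules over a coring $\Cc$, and the resolution
property implies that $\Cc$ is the sum of the images of these canonical maps. We construct a
non-separated $X$ on which all vector bundles descend to the ring of global functions. The
comatrix corings then reach no more of $\Cc$ than Sweedler's canonical coring does, and this
is not enough.

In Section~\ref{se:2}, we study descent on a \emph{doubled surface}, the union of a normal
surface and of a modification of it at one point. The failure of a vector bundle to descend
is measured by a nonnegative integer, its defect, which is a difference of second Chern
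numbers. This invariant is not new: it is a symmetrized form of the local Euler
characteristic of Wahl \cite{Wahl}, and its positivity is well known from the study of
bundles on blown up surfaces \cite{FM,Buchdahl}. What matters for us is that the inequality
holds for all bundles, whatever their rank and without any stability condition. A relation
between cycles in an ambient scheme can therefore force every vector bundle to descend.

In Section~\ref{se:3}, we produce such a relation by forming the mapping torus of an
endomorphism of a doubled plane. Gluings of this kind are a classical way to destroy line
bundles, see for example \cite{Horrocks}; here they act on bundles of all ranks. The main
result is Theorem~\ref{th:main}: there is an integral threefold with affine diagonal that
does not have the resolution property. It is the union of three affine open subsets, and
this number is minimal.

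In Section~\ref{se:4}, we give two applications. The first is that the $K$-theory of vector
bundles can differ from that of perfect complexes on a scheme with affine diagonal. The
second concerns Grothendieck's question whether every torsion class in $H^2(X,\Gm)$ comes
from an Azumaya algebra. Gabber proved this when $X$ has an ample line bundle, see
\cite{dJ}. We show that an affine diagonal does not suffice. The standard counterexamples to
these two statements, in \cite[8.6]{TT} and \cite[Cor.~3.11]{EHKV}, are obtained by doubling
a point of codimension at least two, and their diagonals are not affine.

The threefold of Section~\ref{se:3} is not normal. In Section~\ref{se:5}, we show that
normality does not help, by constructing a toric counterexample of dimension four. We stress
that none of our examples is separated. We do not decide whether all separated schemes have
the resolution property, see Remark~\ref{re:sep}.

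\section{Preliminary results}\label{se:1}
Throughout, $k$ is an arbitrary field. A vector bundle is a locally free sheaf of finite
rank, and $V^*$ is the dual of $V$. Recall that a scheme has affine diagonal if and only if
it has a covering by affine open subsets whose pairwise intersections are affine.

\subsection*{The coring of an affine covering}
Let $X$ be a noetherian scheme with affine diagonal, and let $(X_i)$ be a finite affine open
covering. Write $X_{ij}=X_i\cap X_j$, and put
$$A=\prod_i\Oo(X_i),\qquad \Cc=\prod_{i,j}\Oo(X_{ij}).$$
We let $A$ act on $\Cc$ from the left through the first index, and from the right through
the second one. Then $\Cc\ot_A\Cc=\prod_{i,j,l}\Oo(X_i\cap X_j\cap X_l)$, and $\Cc$ is an
$A$-coring, with $\Delta(c)_{ijl}=c_{il}$ and $\varepsilon(c)_i=c_{ii}$; restriction maps are
omitted from the notation. A right $\Cc$-comodule is a gluing datum, so the category
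$\Mm^\Cc$ of right comodules is equivalent to the category of quasi-coherent sheaves on $X$.
The sheaf $V$ corresponds to $\Sigma=\prod_j\Gamma(X_j,V)$, with coaction
$$\Sigma\to\Sigma\ot_A\Cc=\prod_{i,j}\Gamma(X_{ij},V),\qquad
u\mapsto u_{[0]}\ot_Au_{[1]}=(u_j)_{i,j}.$$
Vector bundles correspond to the objects of $\Mm^\Cc_{\rm fgp}$, the comodules that are
finitely generated and projective over $A$. For such a comodule, and $B=\End^\Cc(\Sigma)$,
we have the comatrix coring $\Sigma^*\ot_B\Sigma$ and its canonical map
\begin{equation}\label{eq:can}
\can_\Sigma:\ \Sigma^*\ot_B\Sigma\to\Cc,\qquad
\can_\Sigma(\xi\ot_B u)=\xi(u_{[0]})u_{[1]}=\bigl(\xi_i(u_j)\bigr)_{i,j}.
\end{equation}
The next statement is the argument of \cite[Sec.~3]{CDV}, applied to a family of comodules
as in \cite{EG2}.

\begin{proposition}\label{pr:can}
If $X$ has the resolution property, then
\begin{equation}\label{eq:surj}
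\Cc=\sum_{\Sigma\in\Mm^\Cc_{\rm fgp}}\im(\can_\Sigma).
\end{equation}
\end{proposition}

\begin{proof}
A quasi-coherent sheaf on $X$ is the union of its coherent subsheaves. Hence the right
comodule $\Cc$ is the sum of the images of the colinear maps $f:\ \Sigma\to\Cc$ with
$\Sigma\in\Mm^\Cc_{\rm fgp}$. For such an $f$, put $\xi=\varepsilon\circ f\in\Sigma^*$.
Colinearity and the counit property give
$f(u)=\xi(u_{[0]})u_{[1]}=\can_\Sigma(\xi\ot_Bu)$.
\end{proof}

We record a well-known fact, which shows that a counterexample needs at least three charts.

\begin{proposition}\label{pr:two}
If $X=X_1\cup X_2$, then $X$ has the resolution property.
\end{proposition}

\begin{proof}
Let $F$ be coherent, and choose surjections $p_i:\ \Oo^{n_i}\to F$ on $X_i$. On the affine
scheme $X_{12}$, there are matrices $u$ and $v$ with $p_2u=p_1$ and $p_1v=p_2$. Then
$$(p_1\ \ 0)\begin{pmatrix}1&v\\0&1\end{pmatrix}=(p_1\ \ p_2)
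=(0\ \ p_2)\begin{pmatrix}1&0\\u&1\end{pmatrix}.$$
So the surjections $(p_1\ \ 0)$ on $X_1$ and $(0\ \ p_2)$ on $X_2$ differ by an automorphism
of $\Oo^{n_1+n_2}$ on $X_{12}$, and they glue to a surjection from a vector bundle onto $F$.
\end{proof}

\subsection*{Pinching}
We will use the following result of Ferrand \cite[Sec.~5]{Ferrand}. Let $D'$ be a closed
subscheme of an affine scheme $M'$, and $D'\to D$ a finite morphism to an affine scheme. The
pushout $M$ of $M'\leftarrow D'\to D$ in the category of ringed spaces is the spectrum of
$\Oo(M')\times_{\Oo(D')}\Oo(D)$. The morphism $D\to M$ is a closed immersion, and $M'\to M$
is finite and restricts to an isomorphism $M'\setminus D'\to M\setminus D$.

\subsection*{Toric varieties}
Toric varieties are normal, and their tori are split; we refer to \cite{Danilov,Fulton}. We
identify a ray of a fan with its primitive generator, and write $\langle\cdots\rangle$ for
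the cone spanned by a set of vectors. If $\langle u,v\rangle$ is a two-dimensional cone of
the fan, then $[u,v]$ denotes the corresponding orbit closure, and $\mu(u,v)=\mu(v,u)$ the
index of $\ZZ u+\ZZ v$ in its saturation. An integral linear form $m$ with $m(u)=0$ defines
a rational function on the invariant divisor $D_u$, and the divisor of this function is
\begin{equation}\label{eq:div}
\sum_v\frac{m(v)}{\mu(u,v)}\,[u,v],
\end{equation}
where $v$ runs through the rays that span a two-dimensional cone of the fan with $u$, see
\cite[Sec.~5.1]{Fulton}. In particular, the cycle \eqref{eq:div} is rationally equivalent to
zero.

If $S$ is a complete toric surface, and $W$ a vector bundle on $S$ with trivial determinant,
then
\begin{equation}\label{eq:RR}
\chi(S,W)=\rk W-\int_Sc_2(W).
\end{equation}
For smooth $S$ this is the Riemann--Roch Theorem, since $\chi(S,\Oo_S)=1$. In general, there
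is a toric resolution $r:\ S'\to S$, and $Rr_*\Oo_{S'}=\Oo_S$. By the projection formulas,
neither side of \eqref{eq:RR} changes if we pull back along $r$.

\section{Doubled surfaces and descent theory}\label{se:2}
Let $S$ and $\wt S$ be normal integral separated surfaces of finite type over $k$, let
$o\in S$ be a closed point, and let $\pi:\ \wt S\to S$ be a proper morphism which is an
isomorphism over $S\setminus\{o\}$. Put $E=\pi^{-1}(o)$. Gluing $S$ and $\wt S$ along
$S\setminus\{o\}=\wt S\setminus E$, we obtain an integral non-separated scheme
$$Y=S\cup\wt S,$$
which we call a \emph{doubled surface}. As a set, $Y$ is the disjoint union of $S$ and $E$.

Let $V$ be a vector bundle on $Y$, with restrictions $V_S$ and $V_{\wt S}$. Since $S$ is
normal, sections of $V_S$ extend uniquely across $o$. Restriction to $\wt S\setminus E$
therefore defines an inclusion $\pi_*V_{\wt S}\subset V_S$. The quotient, as well as
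$R^1\pi_*V_{\wt S}$, is a coherent sheaf supported at $o$, and we put
$$\ell(V)=\dim_k\bigl(V_S/\pi_*V_{\wt S}\bigr)+\dim_kR^1\pi_*V_{\wt S}.$$
This is the local Euler characteristic of \cite{Wahl}.

\begin{definition}
The \emph{defect} of $V$ is the nonnegative integer
$$\delta(V)=\ell(V\oplus V^*)=\ell(V)+\ell(V^*).$$
We say that $V$ \emph{descends} if the identity of $V$ over $S\setminus\{o\}$ extends to an
isomorphism $\pi^*V_S\to V_{\wt S}$.
\end{definition}

The defect does not change if $S$ is replaced by an open neighbourhood of $o$.

\begin{lemma}\label{le:zero}
If $\delta(V)=0$, then $V$ descends.
\end{lemma}

\begin{proof}
We have $\pi_*V_{\wt S}=V_S$, so the counit of the adjunction $(\pi^*,\pi_*)$ is a map
$\theta:\ \pi^*V_S\to V_{\wt S}$ extending the identity. In the same way, we obtain
$\theta':\ \pi^*V_S^*\to V_{\wt S}^*$. The transpose of $\theta'$ is inverse to $\theta$ on a
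dense open subset of the integral scheme $\wt S$, hence everywhere.
\end{proof}

\begin{lemma}\label{le:chern}
Write $W=V\oplus V^*$. If $S$ is complete, then
\begin{equation}\label{eq:chi}
\delta(V)=\chi(S,W_S)-\chi(\wt S,W_{\wt S}).
\end{equation}
If $S$ and $\wt S$ are complete toric surfaces, then
\begin{equation}\label{eq:c2}
\delta(V)=\int_{\wt S}c_2(W)-\int_Sc_2(W).
\end{equation}
\end{lemma}

\begin{proof}
The fibres of $\pi$ have dimension at most one, so the Leray spectral sequence gives
$$\chi(\wt S,W_{\wt S})=\chi(S,\pi_*W_{\wt S})-\dim_kR^1\pi_*W_{\wt S}=\chi(S,W_S)-\ell(W).$$
This is \eqref{eq:chi}. As $\det W$ is trivial, \eqref{eq:c2} follows from \eqref{eq:chi} and
\eqref{eq:RR}.
\end{proof}

We now relate descent on $Y$ to the canonical maps \eqref{eq:can}.

\begin{proposition}\label{pr:obstruction}
Let $X$ be a noetherian scheme with affine diagonal, and $g:\ Y\to X$ a morphism from a
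doubled surface. Assume that
\begin{enumerate}
\item $g^*V$ descends, for every vector bundle $V$ on $X$;
\item $g(z)\neq g(o)$, for some $z\in E$.
\end{enumerate}
Then \eqref{eq:surj} fails for every finite affine open covering of $X$. In particular, $X$
does not have the resolution property.
\end{proposition}

\begin{proof}
Choose $i$ and $j$ with $g(o)\in X_i$ and $g(z)\in X_j$. The generic point of $Y$ is mapped
into $X_{ij}$, so we have a ring morphism $g^*:\ \Oo(X_{ij})\to k(Y)$.

Take a vector bundle $V$ on $X$, and sections $\xi\in\Gamma(X_i,V^*)$ and
$u\in\Gamma(X_j,V)$. The rational section $g^*u$ of $g^*V$ is regular at $z$. The rational
section $g^*\xi$ of $g^*V^*$ is regular at $o$; since $g^*V^*$ descends, it is also regular
at every point of $E$. It follows that $g^*(\xi(u))\in\Oo_{Y,z}$.

Suppose that \eqref{eq:surj} holds. By \eqref{eq:can}, every element of $\Oo(X_{ij})$ is a sum
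of functions of the form $\xi(u)$, hence $g^*(\Oo(X_{ij}))\subset\Oo_{Y,z}$. Since $X_{ij}$
is affine, the morphism $\Spec\Oo_{Y,z}\to X_j$ then factors through $X_{ij}$, and we find
that $g(z)\in X_i$. Now $g(o)$ and $g(z)$ are the prime ideals of $\Oo(X_i)$ obtained by
pulling back the maximal ideals along
$$\Oo(X_i)\xrightarrow{g^*}\Oo_{Y,o}\subset\Oo_{Y,z}.$$
The inclusion is local, because $\pi(z)=o$. Thus $g(z)=g(o)$, which contradicts (2). The last
statement follows from Proposition~\ref{pr:can}.
\end{proof}

\section{A threefold without the resolution property}\label{se:3}
\subsection*{The doubled plane}
Let $o$ be the origin of $\Aa^2=\Spec k[x,y]\subset\PP^2$, and let $\wt\PP^2$ be the blowup of
$\PP^2$ at $o$, with exceptional curve $E\cong\PP^1$. We consider the doubled surface
$\ol Y=\PP^2\cup\wt\PP^2$ and its open part $Y$ lying over $\Aa^2$. Both are smooth. $Y$ is
covered by the three charts
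$$Y_0=\Spec k[x,y],\qquad Y_1=\Spec k[x,y/x],\qquad Y_2=\Spec k[x/y,y],$$
and their pairwise intersections are affine:
$$Y_{01}=\Spec k[x^{\pm1},y],\quad Y_{02}=\Spec k[x,y^{\pm1}],\quad
Y_{12}=\Spec k[x,(y/x)^{\pm1}].$$
Adding the two remaining standard charts of $\PP^2$, we obtain five charts covering $\ol Y$.
The two new charts lie in both of the separated schemes $\PP^2$ and $\wt\PP^2$, so all pairwise
intersections are again affine.

Fix an integer $d\geq2$. The substitution $x\mapsto x^d$, $y\mapsto y^d$ defines a finite
$k$-morphism
$$\varphi:\ \ol Y\to\ol Y,$$
and $\varphi^{-1}(U)=U$ for each of the five charts $U$. The restrictions of $\varphi$ to
$\PP^2$ and $\wt\PP^2$ have degree $d^2$, and the restriction to $E$ has degree $d$.

\begin{lemma}\label{le:family}
The defect on $Y$ has the following properties.
\begin{enumerate}
\item If $\Vv$ is a vector bundle on $Y\times\Aa^1$, then the defect of the fibre $\Vv_t$,
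computed over the residue field of $t$, is the same for all points $t\in\Aa^1$.
\item If $V$ is a vector bundle on $Y$, then $\delta(\varphi^*V)=d^2\delta(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) By the Quillen--Suslin Theorem \cite{Lam}, $\Vv$ is free on $Y_0\times\Aa^1=\Aa^3$. The
open subsets $Y$ and $\PP^2\setminus\{o\}$ cover $\ol Y$, and their intersection lies in
$Y_0$. We can thus glue $\Vv$ to a free sheaf on $(\PP^2\setminus\{o\})\times\Aa^1$, and extend
it to $\ol Y\times\Aa^1$. The defects of the fibres are unchanged. They are now given by
\eqref{eq:chi}, and both Euler characteristics in this formula are constant in flat
projective families.

2) In the same way, extend $V$ to a vector bundle $\ol V$ on $\ol Y$. Then $\varphi^*\ol V$
extends $\varphi^*V$, and pulling back along $\varphi$ multiplies both integrals in
\eqref{eq:c2} by $d^2$.
\end{proof}

\subsection*{The mapping torus}
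Let $\ol X$ be the pushout, in the category of ringed spaces, of the inclusion
$\ol Y\times\{0,1\}\subset\ol Y\times\PP^1$ and the finite morphism
$$\ol Y\times\{0,1\}\to\ol Y,\qquad (p,0)\mapsto p,\quad (p,1)\mapsto\varphi(p).$$
It comes with morphisms $\nu:\ \ol Y\times\PP^1\to\ol X$ and $\iota:\ \ol Y\to\ol X$ such that
\begin{equation}\label{eq:glue}
\nu(p,0)=\iota(p)\qquad{\rm and}\qquad\nu(p,1)=\iota(\varphi(p)).
\end{equation}
If $U\subset\ol Y$ and $T\subset\PP^1$ are open, with $\varphi^{-1}(U)=U$ and $0,1\in T$, then
$\nu(U\times T)$ is open in $\ol X$, and its inverse image is $U\times T$. In particular, we
have the open subspaces
$$X=\nu(Y\times\Aa^1),\qquad X_i=\nu(Y_i\times\Aa^1)\quad(i=0,1,2),\qquad
\ol X_0=\nu(\PP^2\times\PP^1).$$

\begin{proposition}\label{pr:scheme}
$X$ and $\ol X$ are integral $k$-schemes of finite type and of dimension three, with affine
diagonal. The morphism $\nu$ is finite, and $\iota$ is a closed immersion. $X$ is the union of
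the three affine open subsets
$$X_i=\Spec\{f\in\Oo(Y_i)[t]~|~f(1)=\varphi^*(f(0))\}.$$
\end{proposition}

\begin{proof}
Let $U$ and $T$ be as above, and assume that they are affine and nonempty. By Ferrand's
result, $\nu(U\times T)$ is the spectrum of
$$R=\{f\in\Oo(U\times T)~|~f|_{U\times\{1\}}=\varphi^*(f|_{U\times\{0\}})\},$$
and $\Oo(U\times T)$ is a finite $R$-module. Hence $R$ is a domain of dimension three, and it
is a finitely generated $k$-algebra by the Artin--Tate Lemma. Let $U$ run through the five
charts, and $T$ through the complements of two distinct closed points of
$\PP^1\setminus\{0,1\}$. We obtain a finite affine open covering of $\ol X$. The intersection of
two of its members is of the form $\nu((U\cap U')\times(T\cap T'))$, so it is affine and
nonempty. All the statements follow.
\end{proof}

The description of $R$ says that we have an exact sequence
\begin{equation}\label{eq:seq}
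0\to\Oo_{\ol X}\to\nu_*\Oo_{\ol Y\times\PP^1}\to(\iota\varphi)_*\Oo_{\ol Y},
\end{equation}
in which the last map is $f\mapsto f|_1-\varphi^*(f|_0)$.

The morphism $\ol Y\to\PP^2$ given by the identity on $\PP^2$ and by the blowdown on $\wt\PP^2$
commutes with $\varphi$. It therefore induces a retraction $q:\ \ol X\to\ol X_0$ onto the dense
open subscheme $\ol X_0$, which restricts to a retraction $q:\ X\to X_0$.

\begin{theorem}\label{th:descent}
For every vector bundle $V$ on $X$, the identity of $V|_{X_0}$ extends to a unique isomorphism
$q^*(V|_{X_0})\cong V$. Consequently, $q^*$ and restriction to $X_0$ are inverse tensor
equivalences between the categories of vector bundles on $X_0$ and on $X$. The same holds for
$\ol X$ and $\ol X_0$.
\end{theorem}

\begin{proof}
Let $(X',X'_0,Y',T)$ be either $(X,X_0,Y,\Aa^1)$ or $(\ol X,\ol X_0,\ol Y,\PP^1)$, and let $V$
be a vector bundle on $X'$. Put $V'=q^*(V|_{X'_0})$, and let $\theta$ be the identification of
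$V'$ and $V$ over $X'_0$.

Let $\Vv$ be the restriction of $\nu^*V$ to $Y\times\Aa^1$. It follows from \eqref{eq:glue}
that $\Vv_1\cong\varphi^*\Vv_0$. Using the two parts of Lemma~\ref{le:family}, we find
$$\delta(\Vv_0)=\delta(\Vv_1)=d^2\delta(\Vv_0).$$
Hence $\delta(\Vv_0)=0$, and then $\delta(\Vv_\eta)=0$ at the generic point $\eta$ of $\Aa^1$.
By Lemma~\ref{le:zero}, applied over the field $k(\eta)$, the bundle $\Vv_\eta$ descends. This
means that $\nu^*\theta$ and $\nu^*\theta^{-1}$ are regular at the generic point of $E\times T$.
They are already defined on the complement of this prime divisor, and $Y'\times T$ is smooth,
so they extend to the whole of $Y'\times T$.

Let $s$ be the extension of $\nu^*\theta$. It is a section of $\nu^*H$, where $H$ is the vector
bundle $V'^*\ot V$. Tensoring \eqref{eq:seq} with $H$, we see that $s$ comes from a section of
$H$ if and only if $s|_1=\varphi^*(s|_0)$. This is an equality between two sections of a vector
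bundle on the integral scheme $Y'$. It holds on $Y'\setminus E$, since $\theta$ is defined over
$X'_0$, so it holds everywhere. Thus $\theta$ extends to $X'$. The same argument applies to
$\theta^{-1}$.

Finally, a morphism of vector bundles on the integral scheme $X'$ is determined by its
restriction to $X'_0$. This shows that the two extensions are unique and inverse to each
other, and that they are natural in $V$ and compatible with tensor products.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{th:main}
Let $k$ be a field. The scheme $X$ is an integral threefold of finite type over $k$, it has
affine diagonal, and it is covered by three affine open subsets. It does not have the
resolution property. More precisely, we have the following.
\begin{enumerate}
\item The canonical maps $\can_\Sigma$, $\Sigma\in\Mm^\Cc_{\rm fgp}$, are not jointly
surjective.
\item The ideal sheaf of the closed point $\iota(o)$ is not a quotient of a vector bundle.
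\end{enumerate}
\end{theorem}

\begin{proof}
The first sentence is contained in Proposition~\ref{pr:scheme}.

1) By Theorem~\ref{th:descent}, $\iota^*V$ descends for every vector bundle $V$ on $X$. Since
$\iota:\ Y\to X$ is injective, Proposition~\ref{pr:obstruction} applies.

2) Let $f:\ V\to\Oo_X$ be a map from a vector bundle that vanishes at $\iota(o)\in X_0$. By
Theorem~\ref{th:descent}, $f$ is the pullback along $q$ of its restriction to $X_0$. As $q$
maps $\iota(E)$ to $\iota(o)$, $f$ vanishes at every point of $\iota(E)$. But the ideal sheaf of
$\iota(o)$ is the unit ideal at these points.
\end{proof}

\begin{remarks}
1) The ring $B=\End^\Cc(A)=\Gamma(X,\Oo_X)$ is equal to $\Oo(X_0)$. In the language of
\cite{CDV}, Theorem~\ref{th:descent} states that $\bullet\ot_BA$ is an equivalence between the
finitely generated projective $B$-modules and $\Mm^\Cc_{\rm fgp}$. Nevertheless $(\Cc,A)$ is
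not a Galois coring, since $A\ot_BA\to\Cc$ is not even surjective.

2) By Proposition~\ref{pr:two}, the number of affine charts in Theorem~\ref{th:main} cannot be
lowered.
\end{remarks}

\section{$K$-theory and Brauer groups}\label{se:4}
We keep the notation of Section~\ref{se:3}. Recall that a complex is called strictly perfect
if it is a bounded complex of vector bundles, and perfect if it is locally quasi-isomorphic to
a strictly perfect one. We write $K_0^{\rm vb}$ for the Grothendieck group of vector bundles,
and $K_0$ for that of perfect complexes.

\begin{theorem}\label{th:K}
Let $z$ be a closed point of $\nu(E\times(\Aa^1\setminus\{0,1\}))$. The skyscraper sheaf $k(z)$
is a perfect complex on $X$ and on $\ol X$, with the following properties.
\begin{enumerate}
\item On $X$, it is not quasi-isomorphic to a strictly perfect complex.
\item Its class has infinite order in the cokernel of $K_0^{\rm vb}(\ol X)\to K_0(\ol X)$.
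\end{enumerate}
\end{theorem}

\begin{proof}
The morphism $\nu$ is an isomorphism over a neighbourhood of $z$. So $z$ is a regular point,
and $k(z)$ is perfect.

1) Suppose that $k(z)$ is quasi-isomorphic to a bounded complex of vector bundles $V^\bullet$.
Since $z\notin X_0$, the complex $V^\bullet|_{X_0}$ is exact, hence locally split. Then
$V^\bullet\cong q^*(V^\bullet|_{X_0})$ is exact, which is absurd.

2) The formula
$$\lambda(F)=\chi(\wt\PP^2\times\PP^1,L\nu^*F)-\chi(\PP^2\times\PP^1,L\nu^*F)$$
defines a group morphism $\lambda:\ K_0(\ol X)\to\ZZ$. If $V$ is a vector bundle, then, by
Theorem~\ref{th:descent}, the restriction of $\nu^*V$ to $\wt\PP^2\times\PP^1$ is the pullback
of its restriction to $\PP^2\times\PP^1$. The projection formula gives $\lambda(V)=0$. On the
other hand, $\lambda(k(z))=[k(z):k]\neq0$.
\end{proof}

In the next result, cohomology is taken in the \'etale topology, and $\Br(X)$ is the subgroup of
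$H^2(X,\Gm)$ formed by the classes of Azumaya algebras.

\begin{theorem}\label{th:Br}
$H^2(X,\Gm)$ contains a cyclic subgroup of order $d-1$ whose intersection with $\Br(X)$ is
trivial. In particular, if $d\geq3$, then $\Br(X)\neq H^2(X,\Gm)_{\rm tors}$.
\end{theorem}

\begin{proof}
We claim that the sequence of \'etale sheaves on $X$
$$1\to\Gm\to\nu_*\Gm\to(\iota\varphi)_*\Gm\to1,$$
with last map $f\mapsto f|_1\cdot\varphi^*(f|_0)^{-1}$, is exact. Left exactness follows from
\eqref{eq:seq}, which remains exact after \'etale base change. The stalk of $\nu_*\Oo$ at a
geometric point is a semilocal ring, which maps onto the stalk of
$\iota_*\Oo\times(\iota\varphi)_*\Oo$. Units lift along a surjection of semilocal rings, and
the claim follows.

Direct image along a finite morphism is exact for the \'etale topology, so we obtain an exact
sequence
$$\Pic(Y\times\Aa^1)\xrightarrow{\beta}\Pic(Y)\xrightarrow{\partial}H^2(X,\Gm),\qquad
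\beta(M)=M_1\ot\varphi^*M_0^{-1}.$$
Let $L=\Oo_Y(-E)$ and $\alpha=\partial(L)$. We have $\varphi^*L\cong L^d$, so $\beta$ maps the
pullback of $L$ to $L^{1-d}$, and $(d-1)\alpha=0$. For any $M$, the fibres $M_0$ and $M_1$ have
the same degree on $E$, so the degree of $\beta(M)$ on $E$ is divisible by $d-1$. As $L$ has
degree one on $E$, the order of $\alpha$ is exactly $d-1$.

$L$ is trivial on $Y_0$, hence $\alpha|_{X_0}=0$. Suppose that $n\alpha$ is the class of an
Azumaya algebra $\Lambda$. By Theorem~\ref{th:descent}, $\Lambda$ and $q^*(\Lambda|_{X_0})$ are
isomorphic as algebras. We conclude that $n\alpha=q^*(n\alpha|_{X_0})=0$.
\end{proof}

\section{The case of normal schemes}\label{se:5}
In Section~\ref{se:3}, the vanishing of the defect came from identifying two divisors. We will
now obtain it from rational equivalences on two complete toric varieties.

Consider the lattice $\ZZ^4$, with coordinates $x_1,\dots,x_4$, and let $a_1,a_2,a_3$ be the
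first three basis vectors. The index $i\in\{1,2,3\}$ is read modulo $3$. Put
$$b_i=5a_i+2a_{i+1}+a_{i+2},\qquad n_\pm=(1,1,1,\pm1),\qquad c=(-1,-1,-1,0).$$
Since $n_++n_-=2(a_1+a_2+a_3)$, the cone $\sigma=\langle a_1,a_2,a_3,n_+,n_-\rangle$ is the cone
over a triangular bipyramid. Its facets are the six cones $\langle a_i,a_{i+1},n_\pm\rangle$, and
$-c$ lies in its interior. Therefore $\sigma$ and the six cones
$\langle a_i,a_{i+1},n_\pm,c\rangle$ are the maximal cones of a complete fan $\Phi$.

The relation
$$2b_i+a_{i+1}=b_{i+1}+9a_i$$
shows that $Q_i=\langle a_i,a_{i+1},b_{i+1},b_i\rangle$ is the cone over a convex quadrilateral,
with the vertices in this cyclic order. Let $Q_0=\langle b_1,b_2,b_3\rangle$. In the hyperplane
$x_4=0$ we have $\det(a_i,a_{i+1},b_{i+1})=2$ and $\det(b_1,b_2,b_3)=104$. So the four polygons
are positively oriented, and their oriented boundaries add up to that of the triangle
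$a_1a_2a_3$. It follows that $Q_0,\dots,Q_3$ subdivide $\langle a_1,a_2,a_3\rangle$. This is the
familiar twisted subdivision of a triangle, which is used to construct non-projective toric
threefolds. Replacing $\sigma$ by the eight pyramids $\langle Q_j,n_\pm\rangle$, we obtain a
refinement $\wt\Phi$ of $\Phi$. No cone of $\Phi$ other than $\sigma$ is subdivided.

Let $\pi:\ \wt Z\to Z$ be the corresponding morphism of complete toric fourfolds, and let $w\in Z$
be the fixed point given by $\sigma$. Then $\pi$ is an isomorphism over $Z\setminus\{w\}$. We glue
$Z$ and $\wt Z$ along this open subset, and call the result $N$. It is a normal integral scheme of
finite type over $k$.

\begin{lemma}\label{le:toricdiag}
$N$ has affine diagonal.
\end{lemma}

\begin{proof}
$N$ is covered by the affine toric chart $U_\sigma\subset Z$ and the charts $U_\tau\subset\wt Z$,
with $\tau$ a maximal cone of $\wt\Phi$. As $\wt Z$ is separated, we only have to look at
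$U_\sigma\cap U_\tau$. This is the union of the $U_\gamma$, where $\gamma$ is a proper face of
$\sigma$ which is also a face of $\tau$. Among these $\gamma$ there is a largest one. It is
$\langle n_\pm\rangle$ if $\tau=\langle Q_0,n_\pm\rangle$, and it is
$\langle a_i,a_{i+1},n_\pm\rangle$ if $\tau=\langle Q_i,n_\pm\rangle$ or
$\tau=\langle a_i,a_{i+1},n_\pm,c\rangle$. So the intersection is affine.
\end{proof}

\begin{lemma}\label{le:relation}
The rational equivalence
\begin{equation}\label{eq:relation}
\sum_{i=1}^3\bigl([a_i,a_{i+2}]+[a_i,n_+]+[a_i,n_-]\bigr)\sim\sum_{i=1}^3[a_i,c]
\end{equation}
holds both on $Z$ and on $\wt Z$.
\end{lemma}

\begin{proof}
The rays that span a two-dimensional cone of $\Phi$ with $a_i$ are $a_{i+1}$, $a_{i+2}$, $n_+$,
$n_-$ and $c$. In $\wt\Phi$ there is one more, namely $b_i$. The linear form $x_{i+2}$ vanishes at
$a_i$, and its values at these six vectors are $0,1,1,1,-1,1$. The coefficients in \eqref{eq:div}
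are integers, so the index $\mu$ is $1$ whenever the value is $\pm1$. We find that
\begin{align*}
[a_i,a_{i+2}]+[a_i,n_+]+[a_i,n_-]-[a_i,c]&\sim0&&\mbox{on }Z,\\
[a_i,a_{i+2}]+[a_i,n_+]+[a_i,n_-]-[a_i,c]+[a_i,b_i]&\sim0&&\mbox{on }\wt Z.
\end{align*}
It remains to show that $\sum_i[a_i,b_i]\sim0$ on $\wt Z$. Consider the alternating form
$$\omega(u,v)=\sum_{i=1}^3\bigl(x_i(u)x_{i+1}(v)-x_{i+1}(u)x_i(v)\bigr),$$
which does not involve $x_4$. It satisfies $\omega(n_\pm,\bullet)=0$ and
$\omega(a_i,b_i)=2-1=1$. The rays that span a two-dimensional cone of $\wt\Phi$ with $b_i$ are
$a_i$, $b_{i+1}$, $b_{i-1}$ and $n_\pm$. Applying \eqref{eq:div} with $u=b_i$ and
$m=\omega(\bullet,b_i)$, we obtain
$$[a_i,b_i]+\frac{\omega(b_{i+1},b_i)}{\mu(b_i,b_{i+1})}\,[b_i,b_{i+1}]
+\frac{\omega(b_{i-1},b_i)}{\mu(b_{i-1},b_i)}\,[b_{i-1},b_i]\sim0.$$
If we take the sum over $i$, then the last two terms cancel, because $\omega$ is alternating.
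\end{proof}

\begin{theorem}\label{th:normal}
Let $k$ be a field. The scheme $N$ is a normal integral fourfold of finite type over $k$, covered
by affine toric varieties. It has affine diagonal, and it does not have the resolution property.
\end{theorem}

\begin{proof}
In view of Lemma~\ref{le:toricdiag}, only the last statement needs a proof. Let $\gamma$ be one of
the nine cones that occur on the left hand side of \eqref{eq:relation}, and let
$S_\gamma\subset Z$ and $\wt S_\gamma\subset\wt Z$ be the corresponding orbit closures. They are
complete toric surfaces. We have $w\in S_\gamma$, since $\gamma$ is a face of $\sigma$, and
$\wt S_\gamma\to S_\gamma$ is an isomorphism away from $w$. Thus $Y_\gamma=S_\gamma\cup\wt S_\gamma$
is a doubled surface, and we have an injective morphism $g_\gamma:\ Y_\gamma\to N$.

Let $V$ be a vector bundle on $N$, and $W=V\oplus V^*$. The varieties $Z$ and $\wt Z$ are complete,
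so on each of them the degree of $c_2(W)$ on a two-dimensional cycle depends only on its rational
equivalence class. The surfaces $[a_i,c]$ do not contain $w$, so they are the same subschemes of
$N$ whether we form them in $Z$ or in $\wt Z$. Lemma~\ref{le:relation} now gives
$$\sum_\gamma\int_{\wt S_\gamma}c_2(W)=\sum_i\int_{[a_i,c]}c_2(W)
=\sum_\gamma\int_{S_\gamma}c_2(W).$$
By \eqref{eq:c2}, this means that $\sum_\gamma\delta(g_\gamma^*V)=0$. The nine terms are
nonnegative, so all of them vanish, and each $g_\gamma^*V$ descends by Lemma~\ref{le:zero}. The
result follows from Proposition~\ref{pr:obstruction}, applied to any one of the $g_\gamma$.
\end{proof}

\begin{remark}\label{re:sep}
A scheme with affine diagonal is separated if and only if all the maps
$\Oo(X_i)\ot\Oo(X_j)\to\Oo(X_{ij})$ are surjective, that is, if and only if $\can_A$ is surjective.
So \eqref{eq:surj} holds for every separated scheme, and the obstruction used in this paper gives
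no information about the resolution property in that case.
\end{remark}

\end{document}
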